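\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\title{The Volume Deviation of a Convex Body\\ and a Polytope from a Fixed List}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Polytopes in arbitrary position approximate the Euclidean ball better than inscribed
ones, by at least a factor of dimension. We show that this gain is available for all
convex sets at once, when a polytope is measured by the number of bits that specify it.
For every log-concave probability measure on $\R^n$ there is a list of $2^N$ polytopes
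that approximates every convex set up to $CN^{-2/(n-1)}$, with $C$ absolute. This is
optimal, and inscribed polytopes lose a factor $n$. It determines the dependence on the
dimension in the entropy theorem of Dudley and Bronshtein for the symmetric difference
metric.
\end{abstract}

\section{Introduction and main results}

How much must one know about a convex body in order to write down a polytope close to it?
The classical answer counts vertices. By results of Bronshtein and Ivanov \cite{BI} and
Macbeath \cite{Mac}, every convex body $K$ in $\R^n$ contains a polytope $P$ with at most
$N$ vertices such that
\begin{equation}\label{classical}
\vol_n(K\setminus P)\le C\,n\,\vol_n(K)\,N^{-\frac2{n-1}}.
\end{equation}
For the Euclidean ball $B_2^n$ the factor $n$ is needed \cite{GRS}. This factor matters:
at fixed accuracy, it is the difference between $n^{n/2}$ and $C^n$ vertices.

For the ball, the factor disappears when $P$ need not be inscribed. Ludwig, Sch\"utt and
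Werner \cite{LSW} showed this for the volume deviation, Hoehner, Sch\"utt and Werner
\cite{HSW} for the surface area deviation, and Kur \cite{Kur} for a given number of facets.
Gorodzha, Hoehner and Kur \cite{GHK} recently found the true order $n^{-1/2}N^{-2/(n-1)}$
of the relative volume deviation for vertices. Ludwig's asymptotic formula \cite{Lud}
transfers such estimates to a fixed smooth body, but only for $N$ beyond a threshold that
depends on the body. Macbeath's reduction to the ball fails in arbitrary position
\cite{GHK}. So these results do not say whether a general convex body can profit from the
gain.

We prove that it can, if we count bits. That is, we fix a list of $2^N$ polytopes in advance
and approximate each convex set by a member of the list. The error is measured by a
log-concave probability measure, the main example being normalized volume on a convex body.

\begin{theo}\label{upper}
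There is an absolute constant $C$ with the following property. For all $n\ge2$, all
$N\in\mathbb N$ and every probability measure $\mu$ on $\R^n$ with a log-concave density,
there is a list $\mathcal P$ of at most $2^N$ polytopes such that, for every convex set
$K\subset\R^n$,
$$
\min_{P\in\mathcal P}\ \mu(K\triangle P)\le C\,N^{-\frac2{n-1}}.
$$
\end{theo}

Equivalently, the $\eps$-entropy of the convex sets in $L^1(\mu)$ is at most
$(C/\eps)^{(n-1)/2}$. The exponent goes back to Dudley \cite{Dud} and Bronshtein \cite{Bro},
whose constants depend on $n$. Rounding the vertices in (\ref{classical}) to a grid gives
$(Cn/\eps)^{(n-1)/2}\log(2/\eps)$ for the convex subsets of a convex body. We know of no
published bound with a better dependence on $n$ in this generality. For the Gaussian
measure and fixed $\eps$, the much smaller bound $n^{O(\sqrt n)}$ follows from work of
Klivans, O'Donnell and Servedio \cite{KOS}.

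For the ball, Theorem \ref{upper} cannot be improved, and it fails for inscribed polytopes.

\begin{theo}\label{lower}
There is an absolute constant $c>0$ such that the following holds for all $n\ge2$, all
$N\in\mathbb N$ and every list $\mathcal P$ of at most $2^N$ Borel sets in $\R^n$.
\begin{itemize}
\item[(i)] There is a convex set $K\subset B_2^n$ such that every $P\in\mathcal P$ satisfies
$$\vol_n(K\triangle P)\ge c\,\vol_n(B_2^n)\,N^{-\frac2{n-1}}.$$
\item[(ii)] There is a convex body $K\subset B_2^n$ such that every $P\in\mathcal P$ with
$P\subset K$ satisfies
$$\vol_n(K\setminus P)\ge c\,\vol_n(B_2^n)\min\big\{1,\ n\,N^{-\frac2{n-1}}\big\}.$$
\end{itemize}
\end{theo}

As a consequence, we determine how well an unknown convex set can be recovered from random
points.

\begin{cor}\label{random}
Let $\mu$ be as in Theorem \ref{upper} and let $X_1,\dots,X_N$ be independent with law $\mu$.
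There is a rule, depending only on $\mu$ and $N$, that assigns a polytope $\widehat P$ to the
data $(X_i,\mathbf 1_K(X_i))_{i\le N}$ so that
$$
\E\,\mu(K\triangle\widehat P)\le C\,N^{-\frac2{n+1}}
$$
for every convex set $K$. If $\mu$ is uniform on $B_2^n$, then every rule has expected error
at least $cN^{-2/(n+1)}$ for some $K$.
\end{cor}

The exponent is classical in fixed dimension \cite{MT}. The point is that $c$ and $C$ are
absolute, so that $C^n$ random points suffice for any fixed accuracy. For comparison, the
convex hull of $N$ uniform points in $B_2^n$ misses a proportion of order $nN^{-2/(n+1)}$
for large $N$ \cite{Wie}.

Theorem \ref{upper} is reduced to a statement on convex functions, Proposition
\ref{functions}. Its proof attaches to a convex body the Hessian metric of an optimal
transport map, as studied by Kolesnikov \cite{Kol} and Klartag \cite{Kla}. We show that a
suitable transform of a difference of convex functions is concentrated at low frequencies of
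this metric, and that there are few such frequencies. Approximating convex sets by low
frequencies is the idea of \cite{KOS} in Gaussian space. Bounding heat kernels by Wang's
Harnack inequality \cite{Wang} is a standard device. The main new estimate is the
interpolation inequality of Lemma \ref{landau}. The lower bounds use the removal of caps, as
in \cite{Dud,Bro}, with overlapping random caps as in \cite{Kur}.

Two things are not claimed. We do not improve the number of \emph{vertices} in
(\ref{classical}). Also, the error is measured by a given measure $\mu$. We do not know
whether one list serves all convex bodies, up to affine maps, with the error measured
relative to their own volume.

\section{Notation and auxiliary lemmas}

The letters $c,C$ denote positive absolute constants whose values may vary. We write $h_K$
for the support function of $K$, $K^\circ$ for its polar, and $\|\cdot\|_K$ for its gauge.
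The uniform probability measure on a convex body $Q$ is $\mu_Q$. For a pseudometric $\rho$
on a set, $H(\rho,\eps)$ is the logarithm of the least number of classes in a partition into
classes of diameter at most $\eps$. These logarithms are subadditive under common refinement
of partitions.

\begin{lemma}\label{mix}
Let $n\ge2$ and $a\ge1$. Let $\rho_1,\rho_2,\dots$ be pseudometrics on one set, with values
in $[0,n]$, such that $H(\rho_k,\eps)\le(a/\eps)^{(n-1)/2}$ for $0<\eps\le1$. Let $w_k\ge0$
satisfy $\sum_kw_k\le a$, and $w_k\le ae^{-k/(2n)}$ for $k>4n^2$. Then
$$H\Big(\sum_kw_k\rho_k,\eps\Big)\le(a'/\eps)^{\frac{n-1}2}\qquad(0<\eps\le1),$$
where $a'$ depends only on $a$.
\end{lemma}

\begin{proof}
Put $\eps_k=\eps$ for $k\le4n^2$ and $\eps_k=\eps e^{k/(4n)}$ otherwise. Refine optimal
partitions for the pairs $(\rho_k,\eps_k)$; those with $\eps_k\ge n$ are trivial. The classes
have diameter at most $\sum w_k\eps_k\le a\eps(1+4ne^{-n})\le3a\eps$. At most $4n\log n+1$
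indices satisfy $1<\eps_k<n$. So the logarithm of the number of classes is at most
$$\Big(4n^2+\sum_{k\ge1}e^{-k/16}+4n\log n+1\Big)(a/\eps)^{\frac{n-1}2}
\le(Ca/\eps)^{\frac{n-1}2}.$$
Now replace $\eps$ by $\eps/(3a)$.
\end{proof}

The next lemma combines Milman's $M$-position with Dudley's device \cite{Dud} of recording
the sum of a point and a normal.

\begin{lemma}\label{phase}
Let $D$ be an origin-symmetric convex body in $\R^d$ and $\eta>0$. Then $D\times D^\circ$ has
a Borel partition into at most $(C\max\{1,1/\eta\})^{d/2}$ sets, on each of which
$\langle x-x',y-y'\rangle\le\eta$.
\end{lemma}

\begin{proof}
By Milman's theorem (see \cite[Chapter 8]{AGM}), there is a linear image of $D$ such that it
and its polar are both covered by $C^d$ translates of $B_2^d$. The pairing is invariant, so
we may assume that this image is $D$. Then $D+D^\circ$ is covered by
$C^{2d}(1+4/\sqrt\eta)^d$ balls of radius $\sqrt\eta$. Classify $(x,y)$ by a ball containing
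$x+y$, and use $4\langle x-x',y-y'\rangle\le|(x+y)-(x'+y')|^2$.
\end{proof}

We shall pass from sets to functions as follows.

\begin{lemma}\label{flux}
Let $K_0\subset\R^n$ be a convex body with $0$ in its interior. For a nonempty compact convex
set $K\subset K_0$ put
$$u_K(x)=\max_{\xi\in K_0^\circ}\Big(\langle\xi,x\rangle+(1-h_K(\xi))\|x\|_{K_0}\Big).$$
Then $u_K$ is convex and positively homogeneous, and for any two such sets $K,L$,
$$\vol_n(K\triangle L)\le(n+1)\int_{K_0}|u_K-u_L|\,dx.$$
\end{lemma}

\begin{proof}
Convexity holds because $h_K\le1$ on $K_0^\circ$. On $\partial K_0$ we have $u_K=1+d_K$,
where $d_K(x)=\min\{t\ge0:x\in K+tK_0\}$. By continuity we may assume that the three bodies
are smooth with positive curvature, and that $K$ and $L$ lie in the interior of $K_0$.

The map $\Psi(\theta,t)=\nabla h_K(\theta)+t\nabla h_{K_0}(\theta)$ is a diffeomorphism from
$S^{n-1}\times(0,\infty)$ onto $\R^n\setminus K$, and $d_K(\Psi(\theta,t))=t$. Its Jacobian
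$$J(\theta,t)=h_{K_0}(\theta)\,
\det\big((\nabla^2h_K+t\nabla^2h_{K_0})|_{\theta^\perp}\big)$$
increases with $t$. The ray $\Psi(\theta,\cdot)$ leaves $K_0$ transversally at a point
$z(\theta)=\Psi(\theta,T(\theta))$. Let $\ell(\theta)\le T(\theta)$ be the last $t$ for which
it lies in $L$, with $\ell(\theta)=0$ if there is none. If $\ell>0$, then
$z\in L+(T-\ell)K_0$. Hence $\ell\le(d_K-d_L)_+(z)$ in all cases.

Let $\mathbf n$ be the outer normal of $K_0$ and $dS$ its surface measure. Since
$\partial_\theta z$ differs from $\partial_\theta\Psi$ by multiples of
$\nabla h_{K_0}(\theta)\in K_0$,
$$J(\theta,T(\theta))\,d\theta=\langle\nabla h_{K_0}(\theta),\mathbf n(z)\rangle\,dS(z)
\le h_{K_0}(\mathbf n(z))\,dS(z).$$
Therefore
\begin{align*}
\vol_n(L\setminus K)&\le\int_{S^{n-1}}\ell(\theta)J(\theta,T(\theta))\,d\theta\\
&\le\int_{\partial K_0}(u_K-u_L)_+\,h_{K_0}(\mathbf n)\,dS
=(n+1)\int_{K_0}(u_K-u_L)_+\,dx.
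\end{align*}
Exchange $K$ and $L$ and add.
\end{proof}

We call a probability measure $e^{-V}dx$ on $\R^d$ \emph{regular} if $V$ is smooth and
$\alpha I\le\nabla^2V\le\alpha^{-1}I$ for some $\alpha>0$. No estimate below depends on
$\alpha$.

Let $\mu=e^{-V(x)}dx$ and $\nu=e^{-W(y)}dy$ be regular. By Brenier's theorem and Caffarelli's
regularity and contraction theorems \cite{Caf1,Caf2}, there is a smooth convex function
$\psi$ such that $\nabla\psi$ maps $\nu$ to $\mu$. Its Hessian $\tau=\nabla^2\psi$ lies
between two positive multiples of $I$, and
\begin{equation}\label{MA}
\log\det\tau=V(\nabla\psi)-W.
\end{equation}
We regard $y$ and $x=\nabla\psi(y)$ as two coordinate systems on one manifold. It carries the
measure $\mu$ and the complete Riemannian metric $\langle\tau\,dy,dy\rangle$. Its squared
gradient and weighted Laplacian are
\begin{align*}
\Gamma(f)&=\langle\tau\nabla_xf,\nabla_xf\rangle=\langle\tau^{-1}\nabla_yf,\nabla_yf\rangle,\\
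\cL f&=\tr(\tau\nabla_x^2f)-\langle\nabla W(y),\nabla_xf\rangle
=\tr(\tau^{-1}\nabla_y^2f)-\langle\nabla V(x),\nabla_yf\rangle .
\end{align*}
Measuring the length of a segment in the $y$-coordinates and using the Cauchy--Schwarz
inequality, we see that the Riemannian distance satisfies
\begin{equation}\label{dist}
\operatorname{dist}(x,x')^2\le\langle x-x',y-y'\rangle .
\end{equation}

\begin{lemma}[\cite{Kol}]\label{ricci}
This weighted Riemannian manifold has nonnegative Bakry--\'Emery Ricci curvature.
\end{lemma}

Let $T_t=e^{t\cL}$, a self-adjoint Markov semigroup on $L^2(\mu)$. Let $X_t$ be the
associated diffusion, written $Y_t$ in the $y$-coordinates. We use two standard consequences
of completeness and Lemma \ref{ricci}, due to Wang and to Ledoux; see also \cite{BGL}.

\begin{lemma}[\cite{Wang,Led}]\label{semigroup}
For $t>0$ and bounded measurable $h$,
\begin{equation}\label{harnack}
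(T_th(x))^2\le T_t(h^2)(x')\,\exp\big(\operatorname{dist}(x,x')^2/2t\big).
\end{equation}
If $h$ is also Lipschitz, then
\begin{equation}\label{ledoux}
\|h-T_th\|_{L^1(\mu)}\le\sqrt{2t}\int\sqrt{\Gamma(h)}\,d\mu .
\end{equation}
\end{lemma}

We need a version of (\ref{ledoux}) for increments. Let $f$ be Lipschitz and let $X_0$ have
law $\mu$. Apply (\ref{ledoux}) to $\min\{1,(f-\lambda)_+/\eta\}$, integrate over
$\lambda\in\R$, and let $\eta\to0$ using Fatou's lemma. For a set $E$ we have
$\|\mathbf 1_E-T_t\mathbf 1_E\|_1=\E|\mathbf 1_E(X_t)-\mathbf 1_E(X_0)|$. We obtain
\begin{equation}\label{increment}
\E|f(X_t)-f(X_0)|\le\sqrt{2t}\int\sqrt{\Gamma(f)}\,d\mu .
\end{equation}

The last lemma of this section provides the measure $\nu$.

\begin{lemma}\label{choice}
Let $D$ be an origin-symmetric convex body in $\R^d$ and $0<\eta<1$. There is a regular
measure $\nu=e^{-W}dy$ such that $\nu\{h_D>10d\}\le\eta$ and $\int b\,d\nu\le16$, where
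$$b(y)=\|\nabla W(y)\|_D+\max_{h_D(\xi)\le1}\langle\nabla^2W(y)\xi,\xi\rangle .$$
\end{lemma}

\begin{proof}
Let $\Lambda(y)=\log\int e^{\langle x,y\rangle}d\mu_D(x)$. Then $\nabla\Lambda\in D$,
$\langle\nabla^2\Lambda\,\xi,\xi\rangle\le h_D(\xi)^2$, and
$\langle y,\nabla\Lambda\rangle\ge\Lambda\ge0$. Restricting the integral to
$\frac12(x_0+D)$ with $x_0\in D$ gives $\Lambda\ge\frac12h_D-d\log2$.

Put $R=\sqrt{6/\eta}$. Choose a smooth convex function $\omega$ such that $1/\omega'$
decreases from $1$ on $(-\infty,d]$ to $1/R$ on $[d+3,\infty)$, with slope at least $-1/2$.
Thus $\omega''\le\omega'^2/2$. Let
$$W=\omega(\Lambda)+\tfrac\alpha2|y|^2+\text{const},\qquad\alpha>0.$$
Then $\nu$ is regular. Write $\omega'$ for $\omega'(\Lambda(y))$. Integrating the divergence
of $y\,\omega'e^{-W}$ gives
$$\frac12\int\omega'^2\Lambda\,d\nu+\alpha\int|y|^2d\nu\le d\int\omega'\,d\nu .$$
As $\omega'=1$ where $\Lambda\le d$, we get $\int\omega'^2d\nu\le1+2\int\omega'd\nu$. Hence
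$\int\omega'd\nu\le5/2$, $\int\omega'^2d\nu\le6$ and $\alpha\int|y|^2d\nu\le3d$.

If $h_D(y)>10d$, then $\Lambda(y)\ge d+3$ and $\omega'=R$. This has probability at most
$6/R^2=\eta$. Finally, for small $\alpha$ we have
$b\le\omega'+\alpha\|y\|_D+2\omega'^2$ and $\alpha\int\|y\|_Dd\nu\le1$.
\end{proof}

\section{Proof of Theorem \ref{upper}}

In the next two lemmas, $D$ is an origin-symmetric convex body in $\R^d$, $\mu$ is any regular
measure, and $\nu$ is given by Lemma \ref{choice}. Convexity and the Lipschitz property always
refer to the $x$-coordinates.

\begin{lemma}\label{landau}
Let $F$ and $G$ be convex and $1$-Lipschitz with respect to $\|\cdot\|_D$, let $f=F-G$, and
let $\delta>0$. If $\|f\|_{L^1(\mu)}\le\delta$, then
$$\int\sqrt{\Gamma(f)}\,d\mu\le C\sqrt\delta .$$
\end{lemma}

\begin{proof}
We first treat a linear function $\langle\xi,x\rangle$, with $\xi\ne0$ and $h_D(\xi)\le2$.
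Its squared gradient is $q=\langle\tau\xi,\xi\rangle$. Let $\tau_\xi$ be the derivative of
$\tau$ along $\xi$ in the $y$-coordinates, and put $B=\tau^{-1/2}\tau_\xi\tau^{-1/2}$.
Differentiating (\ref{MA}) twice along $\xi$ gives
$$\cL q=\tr(B^2)+\langle\nabla^2V\tau\xi,\tau\xi\rangle-\langle\nabla^2W\xi,\xi\rangle
\ge\tr(B^2)-4b .$$
By the symmetry of third derivatives, $\nabla_yq=\tau_\xi\xi$. Hence
$\Gamma(q)=|B\tau^{1/2}\xi|^2\le q\tr(B^2)$. For every constant $a>0$ it follows that
\begin{equation}\label{logsub}
\cL\log(q+a)=\frac{\cL q}{q+a}-\frac{\Gamma(q)}{(q+a)^2}\ge-\frac{4b}a .
\end{equation}

Start the diffusion at a point $x$. The process
$$M_t=\langle\xi,X_t-X_0\rangle+\int_0^t\langle\xi,\nabla W(Y_s)\rangle\,ds$$
is a continuous martingale with $\langle M\rangle_t=2\int_0^tq(X_s)\,ds$. It is square
integrable because $\tau$ is bounded. Take $a=a(x)=4\,\E_x\int_0^\delta b(Y_s)\,ds$. The
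function $\log(q+a)$ is bounded, so It\^o's formula and (\ref{logsub}) give
$$\log q(x)\le1+\E_x\log(q(X_s)+a),\qquad0\le s\le\delta .$$
We average over $s$ and use the concavity of the logarithm twice. This yields
\begin{equation}\label{quarter}
q(x)^{1/4}\le e^{1/4}\,\E_x\big(\langle M\rangle_\delta/2\delta+a\big)^{1/4}.
\end{equation}

Put $m=\E_x|M_\delta|$. Let $\sigma$ be the first time at which $|M|=\lambda$, or $\delta$ if
this is earlier. The probability that $\sigma<\delta$ is at most $m/\lambda$. Also
$\E_x\langle M\rangle_\sigma=\E_xM_\sigma^2\le\lambda m$. So
$\mathbb P_x(\langle M\rangle_\delta>\lambda^2)\le2m/\lambda$, and integration over $\lambda$
gives $\E_x\langle M\rangle_\delta^{1/4}\le2\sqrt{2m}$. With (\ref{quarter}),
\begin{equation}\label{linear}
\sqrt{q(x)}\le C\big(\delta^{-1/2}\,\E_x|M_\delta|+\sqrt{a(x)}\big).
\end{equation}
This also holds for $\xi=0$.

Now let $X_0$ have law $\mu$, and take $\xi=\nabla f(X_0)$, so that
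$q(X_0)=\Gamma(f)(X_0)$. By convexity,
$$R_F=F(X_\delta)-F(X_0)-\langle\nabla F(X_0),X_\delta-X_0\rangle\ge0.$$
By stationarity and Lemma \ref{choice},
$$\E R_F=\E\int_0^\delta\langle\nabla F(X_0),\nabla W(Y_s)\rangle\,ds\le16\delta .$$
The same holds for $G$. Since
$$M_\delta=f(X_\delta)-f(X_0)-R_F+R_G+\int_0^\delta\langle\xi,\nabla W(Y_s)\rangle\,ds,$$
we get $\E|M_\delta|\le66\delta$. Moreover $\int a\,d\mu\le64\delta$. Integrating
(\ref{linear}) with respect to $\mu$ proves the lemma.
\end{proof}

Next we count low frequencies. The factor of dimension is gained here, by comparing the
frequencies up to $1/s$ with the heat kernel at the time $ds$, which is $d$ times longer
than $s$.

\begin{lemma}\label{weyl}
Let $Q\subset\R^d$ be a convex body that is covered by $A^d$ translates of $D$, and put
$$S=\{x\in Q:\ h_D(y)\le10d\}.$$
For $s>0$ let $\Pi$ be the spectral projection of $-\cL$ for the interval $[0,1/s]$. Then the
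Hilbert--Schmidt norm on $L^2(\mu)$ satisfies
$$\|\mathbf 1_S\Pi\|_{HS}^2\le A^d\Big(C\max\Big\{1,\frac1{d\,s}\Big\}\Big)^{d/2}.$$
\end{lemma}

\begin{proof}
Put $t=d\,s$. First split $S$ according to a translate of $D$ containing $x$. Then apply Lemma
\ref{phase} with $\eta=t/5$ to the translated point $x$ and the point $y/(10d)$. By
(\ref{dist}), this partitions $S$ into
$$m\le A^d(C\max\{1,1/t\})^{d/2}$$
sets $S_i$ of squared diameter at most $2d\,t$. We discard those of measure zero.

Let $x\in S_i$. Integrating (\ref{harnack}) over $x'\in S_i$ gives
$$(T_th(x))^2\le e^d\|h\|_2^2/\mu(S_i).$$
So the kernel of $T_t$ satisfies $\int p_t(x,x')^2d\mu(x')\le e^d/\mu(S_i)$, and
$\|\mathbf 1_ST_t\|_{HS}^2\le me^d$. Finally, $\Pi=T_t(e^{-t\cL}\Pi)$, and the second factor
has operator norm at most $e^{t/s}=e^d$.
\end{proof}

\begin{prop}\label{functions}
Let $D\subset\R^d$ be an origin-symmetric convex body, and let $Q$ be a convex body that is
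covered by $A^d$ translates of $D$. Consider the convex functions on $\R^d$ that are
$1$-Lipschitz with respect to $\|\cdot\|_D$ and bounded by $1$ in absolute value on $Q$. For
this class and $0<\eps\le1$,
$$H\big(\|\cdot\|_{L^1(\mu_Q)},\,\eps/d\big)\le A^d(C/\eps)^{d/2}.$$
\end{prop}

\begin{proof}
We claim that a subclass of diameter at most $\delta\le2$ can be split into at most
\begin{equation}\label{halving}
\exp\Big(A^d\big(C\max\{1,1/(d\,\delta)\}\big)^{d/2}\Big)
\end{equation}
classes of diameter at most $\delta/2$. The proposition follows by applying the claim for
$\delta=2,1,\frac12,\dots$ until the diameter is at most $\eps/d$. Indeed, at most
$2+\log_2d$ of these values are at least $1/d$, and the other exponents in (\ref{halving})
form a geometric progression with ratio $2^{d/2}$.

To prove the claim, assume $0\in Q$ and put $\eta=\delta/24$. Choose a regular measure $\mu$
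with
$$\int(1+\|x\|_D)\,d|\mu-\mu_Q|\le\eta .$$
Such a measure is obtained by convolving $\mu_Q$ with a narrow Gaussian, multiplying by a wide
Gaussian, and normalizing. Choose $\nu$ by Lemma \ref{choice}, and let $S$ be as in Lemma
\ref{weyl}. Then $\mu(S^c)\le2\eta$.

Fix $G$ in the subclass. To each of its members $F$ we associate
$$f=F-G,\qquad g=\sgn(f)\sqrt{|f|}.$$
As $|f(x)|\le2+2\|x\|_D$, we have $\|g\|_{L^2(\mu)}^2=\|f\|_{L^1(\mu)}\le2\delta$. By Jensen's
inequality, (\ref{increment}) and Lemma \ref{landau},
$$\|g-T_sg\|_2^2\le\E(g(X_s)-g(X_0))^2\le2\,\E|f(X_s)-f(X_0)|\le C\sqrt{s\delta}.$$
The spectral theorem gives $\|g-\Pi g\|_2\le(1-e^{-1})^{-1}\|g-T_sg\|_2$. So, with
$s=c\delta$ and a sufficiently small absolute constant $c$,
\begin{equation}\label{high}
\|g-\Pi g\|_2\le\sqrt\delta/48 .
\end{equation}

The operator $U=\mathbf 1_S\Pi$ has norm at most $1$. With $\kappa=1/150$, at most
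$k=\|U\|_{HS}^2/\kappa^2$ of its singular values exceed $\kappa$. So the image of the unit ball
is covered by $(3/\kappa)^k$ balls of radius $2\kappa$. By Lemma \ref{weyl}, we can therefore
split the subclass into no more classes than (\ref{halving}), in such a way that within each
class
$$\|Ug_1-Ug_2\|_2\le4\kappa\sqrt{2\delta}\le\sqrt\delta/24.$$
By (\ref{high}), $\|\mathbf 1_S(g_1-g_2)\|_2\le\sqrt\delta/12$. Since
$|F_1-F_2|\le|g_1-g_2|(|g_1|+|g_2|)$ everywhere and $|F_1-F_2|\le2$ on $Q$,
$$\int|F_1-F_2|\,d\mu_Q\le\int_S|F_1-F_2|\,d\mu+6\eta
\le\frac{\sqrt\delta}{12}\cdot2\sqrt{2\delta}+\frac\delta4\le\frac\delta2 .$$
This proves the claim.
\end{proof}

\begin{prop}\label{sets}
Let $K_0$ be a convex body in $\R^n$, $n\ge2$. On the compact convex subsets of $K_0$, the
pseudometric $\rho(K,L)=\mu_{K_0}(K\triangle L)$ satisfies
$H(\rho,\eps)\le(C/\eps)^{(n-1)/2}$ for $0<\eps\le1$.
\end{prop}

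\begin{proof}
Put the barycenter of $K_0$ at the origin, and let $D=K_0\cap(-K_0)$. Milman and Pajor
\cite{MP} showed that $\vol_n(D)\ge2^{-n}\vol_n(K_0)$. Comparing volumes, a maximal
$1$-separated set $Z\subset K_0$ for $\|\cdot\|_D$ has at most $6^n$ points, and
$K_0\subset Z+D$. The empty set forms a class of its own. It is therefore enough to treat, for
a fixed $z\in Z$, the sets $K$ that meet $z+D$.

Translate everything by $-z/2$, and write $K_1=K_0-z/2$. Then $K_1$ contains $\frac12D$ and
$-z/2$, and each of our sets $K\subset K_1$ meets $z/2+D$. Every $\xi\in K_1^\circ$ thus
satisfies $h_D(\xi)\le2$, $\langle\xi,z/2\rangle\ge-1$, and $-3\le h_K(\xi)\le1$. Form the
functions $u_K$ of Lemma \ref{flux} with respect to $K_1$. They are convex and $10$-Lipschitz
with respect to $\|\cdot\|_D$, and $0\le u_K\le5$ on $K_1$.

We use their homogeneity to pass to dimension $n-1$. Let
$$K_1^+=K_1\cap\{x_1\ge0\}.$$
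By rescaling we may assume that $\max_{K_1}x_1=1$. For $k\ge1$ put
$$s_k=(1+1/n)^{-k},\qquad Q_k=K_1\cap\{x_1=s_k\},\qquad
w_k=\frac{s_k\vol_{n-1}(Q_k)}{n\vol_n(K_1)}.$$
For $s_k\le s\le s_{k-1}$, where $s_0=1$, the section of $K_1$ at height $s$ lies in
$(s/s_k)Q_k$. Since $s_{k-1}-s_k=s_k/n$, homogeneity gives
\begin{equation}\label{slices}
\frac1{\vol_n(K_1)}\int_{K_1^+}|u_K-u_L|\,dx\le e\sum_{k\ge1}w_k\int|u_K-u_L|\,d\mu_{Q_k}.
\end{equation}

The number $w_k$ is the relative volume of the cone over $Q_k$ with apex $0$. At least half of
this cone lies between the heights $s_{k+1}$ and $s_k$, so $\sum w_k\le2$. Moreover $K_1$
contains a cone over $Q_k$ of height at least $1/2$. Hence
$\vol_{n-1}(Q_k)\le2n\vol_n(K_1)$, and $w_k\le2s_k\le2e^{-k/(2n)}$.

Each $Q_k$ is covered by $6^n\le36^{n-1}$ translates of $2D\cap\{x_1=0\}$. So Proposition
\ref{functions}, with $d=n-1$ and $A=36$, applies to the restrictions of the functions
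$u_K/20$ to the hyperplane of $Q_k$. It shows that the pseudometrics
$$\rho_k(K,L)=\frac{n-1}{20}\int|u_K-u_L|\,d\mu_{Q_k}$$
satisfy the hypothesis of Lemma \ref{mix} with an absolute constant $a$. The half
$K_1\cap\{x_1\le0\}$ is treated in the same way. By Lemma \ref{flux} and (\ref{slices}),
$\rho$ is at most an absolute constant times the sum of the two resulting series
$\sum w_k\rho_k$. Lemma \ref{mix} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Boundaries of convex sets are null sets, so we may restrict to closed convex sets. Let $\phi$
be the upper semicontinuous density of $\mu$ and $m$ its maximum. The sets
$D_k=\{\phi\ge me^{-k}\}$, $k\ge1$, are convex bodies, and
$$\phi\le\sum_{k\ge1}me^{1-k}\mathbf 1_{D_k}\le5\phi .$$
With $w_k=me^{1-k}\vol_n(D_k)$ this gives $\sum w_k\le5$ and
$$\mu(K\triangle L)\le\sum_kw_k\,\mu_{D_k}(K\triangle L).$$
By log-concavity, $\vol_n(D_k)\le k^n\vol_n(D_1)$. Hence
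$w_k\le5k^ne^{1-k}\le14e^{-k/2}$ for $k>4n^2$.

Apply Proposition \ref{sets} to the sets $K\cap D_k$, and then Lemma \ref{mix}. For
$0<\eps\le1$, the convex sets are partitioned into at most $\exp((C/\eps)^{(n-1)/2})$ classes
of diameter at most $\eps$. For each class choose a polytope within $\eps$ of one of its
members. Now take $\eps=C(N\log2)^{-2/(n-1)}$. If this exceeds $1$, the assertion is trivial.
\end{proof}

\section{Proof of Theorem \ref{lower} and Corollary \ref{random}}

Let $\mu$ be the uniform probability measure on $B_2^n$. For $0<r\le1$, $h=\sqrt{1-r^2}$ and
$\theta\in S^{n-1}$, consider the cap
$$C(\theta)=\{x\in B_2^n:\langle x,\theta\rangle>h\}.$$
Put $v=\mu(C(\theta))$, and let $\sigma$ be the normalized surface area of
$C(\theta)\cap S^{n-1}$. With $\gamma=\vol_{n-1}(B_2^{n-1})/\vol_n(B_2^n)\ge1/2$,
$$v=\gamma\int_0^r\frac{t^n\,dt}{\sqrt{1-t^2}},\qquad
\sigma=\frac{n-1}n\,\gamma\int_0^r\frac{t^{n-2}\,dt}{\sqrt{1-t^2}}.$$
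Since $(1-t^2)^{-1/2}$ is increasing, and $\sigma=1/2$ for $r=1$, we obtain
\begin{equation}\label{caps}
\tfrac23r^2\sigma\le v\le2r^2\sigma,\qquad \frac{r^{n-1}}{2n}\le\sigma\le\frac{r^{n-1}}2 .
\end{equation}

\begin{lemma}\label{private}
Let $M\in\mathbb N$ and choose $r$ so that $\sigma=1/(2M)$. There are caps $C_1,\dots,C_M$ of
radius $r$ such that the sets $C_i'=C_i\setminus\bigcup_{j\ne i}C_j$ satisfy
$$\sum_i\mu(C_i')\ge\frac{Mv}2\ge\frac16M^{-\frac2{n-1}}.$$
Moreover $v\le16M^{-(n+1)/(n-1)}$.
\end{lemma}

\begin{proof}
Choose the centers independently and uniformly. A given point of $B_2^n$ lies in one of
$M-1$ random caps with probability at most $M\sigma=1/2$. So $\E\mu(C_i')\ge v/2$. The other
inequalities follow from (\ref{caps}) and $(2n)^{2/(n-1)}\le16$.
\end{proof}

For $I\subset\{1,\dots,M\}$ let $K_I=B_2^n\setminus\bigcup_{i\in I}C_i$. This set is convex.
It contains $C_i'$ if $i\notin I$, and it is disjoint from $C_i'$ if $i\in I$.

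\begin{proof}[Proof of Theorem \ref{lower}]
(i) Take $M=32N$ and choose $I$ uniformly at random. For fixed $P$, the variables
$\mu(C_i'\cap(K_I\triangle P))$ are independent, take values in $[0,v]$, and have means
$\mu(C_i')/2$. Their sum has mean at least $Mv/4$. By Hoeffding's inequality,
$$\mathbb P\big(\mu(K_I\triangle P)\le Mv/8\big)\le e^{-M/32}=e^{-N}.$$
Since $2^Ne^{-N}<1$, some $K_I$ has distance at least $Mv/8\ge cN^{-2/(n-1)}$ from every
member of the list.

(ii) Take $M=N+1$ and choose $r$ so that $\sigma=1/(8M)$. Remove from $B_2^n$ the caps with
$M$ independent uniform centers. The remaining convex body $K$ satisfies
$$\mu(B_2^n\setminus K)\le Mv\le r^2/4\le(1-h^n)/4 .$$
Call a set $P$ large if $\mu(B_2^n\setminus P)\le(1-h^n)/2$. A large set meets the segment
$\{t\theta:h<t\le1\}\subset C(\theta)$ for at least half of all directions $\theta$. So it is
contained in $K$ with probability at most $2^{-M}$. Hence some $K$ contains no large member of
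the list. For this $K$, every $P\in\mathcal P$ with $P\subset K$ satisfies
$$\mu(K\setminus P)\ge\tfrac14(1-h^n)\ge\tfrac14\big(1-e^{-nr^2/2}\big).$$
By (\ref{caps}), $r^2\ge(8N)^{-2/(n-1)}$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{random}]
Let $M=\lceil N^{(n-1)/(n+1)}\rceil$, and let $\mathcal P$ be a list of at most $2^M$ polytopes
given by Theorem \ref{upper}. Put $p(P)=\mu(K\triangle P)$, and let $\widehat p(P)$ be the
proportion of the points $X_i$ that lie in $K\triangle P$. This proportion is determined by
the data. Let $\widehat P$ minimize it over $\mathcal P$.

For each $P$ we have $\E\exp(N(p(P)/2-\widehat p(P)))\le1$. By Jensen's inequality,
$$\E\max_{P\in\mathcal P}\big(p(P)/2-\widehat p(P)\big)\le M/N.$$
Therefore
$$\E\,p(\widehat P)\le2\min_{P\in\mathcal P}p(P)+\frac{2M}N\le CN^{-\frac2{n+1}}.$$

For the lower bound, apply Lemma \ref{private} with $M=\lceil32N^{(n-1)/(n+1)}\rceil$, so that
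$v\le1/(2N)$. Let $K=K_I$ with $I$ uniformly random. With probability at least $1/2$, no
sample point lies in $C_i$. On this event the data are independent of whether $i\in I$. So
every rule has expected error at least
$$\frac14\sum_i\mu(C_i')\ge\frac1{24}M^{-\frac2{n-1}}\ge cN^{-\frac2{n+1}}$$
on average over $I$, and hence for some $I$.
\end{proof}

\end{document}
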